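\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\title{Maximal Independent Sets\\ When the Vertices Speak Simultaneously}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the vertices of a graph arrive one after another, one bit per vertex suffices to find a maximal independent set. We determine how much of this sequential behavior is necessary. In the shared blackboard model, also known as the broadcast congested clique or as multi-round distributed sketching, every vertex knows its incident edges, and in each round all vertices simultaneously publish $s$ bits.

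We prove that finding a maximal independent set takes $\Omega(\log n/\log(s+\log n))$ rounds. This is tight for every $s$ with $\log^3 n\le s\le n$. In particular, with polylogarithmic messages the round complexity is $\Theta(\log n/\log\log n)$. The previous lower bound was $\Omega(\log\log n)$ (Assadi, Kol and Zhang, FOCS 2022).

The bound holds for randomized protocols, on an Erd\H{o}s--R\'enyi random graph, and for independent sets that are only approximately maximal. It also shows that streaming algorithms which keep a small sketch for each vertex need exponentially more passes than general semi-streaming algorithms.
\end{abstract}

\section{Introduction}

In a vertex-arrival stream, a maximal independent set is easy to find: each vertex joins the set unless one of its earlier neighbors has joined. Cormode, Dark and Konrad~\cite{cdk} contrasted this with edge-arrival streams, where one pass requires $\Omega(n^2)$ space and even approximate maximality is expensive. They asked what happens with more passes.

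The greedy algorithm has two advantages over an algorithm that reads an edge stream. Its edges come grouped by vertex, and each vertex acts after hearing from all of its predecessors. To tell these apart, we can keep the first advantage and ration the second. Every vertex sees all of its incident edges, but the vertices must speak at the same time, in a limited number of rounds. This is the \emph{shared blackboard} model. With messages of $O(\log n)$ bits it is the broadcast congested clique~\cite{dko}. It also captures multi-pass streaming algorithms built from per-vertex sketches, in the style of Ahn, Guha and McGregor~\cite{agm}.

The question about edge streams has since been answered: in $\tilde O(n)$ space, $\Theta(\log\log n)$ passes are necessary and sufficient~\cite{acgmw,akns}. On the blackboard an exponential gap remained. With polylogarithmic messages, $\Omega(\log\log n)$ rounds were known to be necessary~\cite{akz}, while the known protocols barely improve on the $O(\log n)$ rounds of Luby's algorithm~\cite{luby,abi}.

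In this paper we close the gap. Luby's algorithm is optimal up to a factor of $O(\log\log n)$, even when every message is heard by the whole graph and computation is free.

\subsection{Our Contributions}

Figure~\ref{fig:results} places the results next to the known bounds.

\begin{itemize}
\item \textbf{Maximal independent sets.} Every protocol with $s$-bit messages needs $\Omega(\log n/\log(s+\log n))$ rounds (Theorem~\ref{thm:main}). Equivalently, $r$ rounds require $s+\log n\ge n^{\Omega(1/r)}$, where the previous bound was $s=\Omega(n^{1/20^{r+1}})$. A standard sampling protocol matches the number of rounds for $\log^3n\le s\le n$ (Theorem~\ref{thm:upper}). The lower bound persists if an $n^{-\epsilon}$ fraction of the vertices may stay uncovered, for any constant $\epsilon>0$.

\item \textbf{Random graphs.} The hard input is simply $G(n,p)$ with $p=n^{-1/2}$. We show that $r$ rounds can find an independent set of only $O(r\log(rs+\log n)/p)$ vertices (Theorem~\ref{thm:random}), whereas every maximal independent set has $\Omega((\log n)/p)$ vertices. The proof eliminates one round at a time without changing the graph. Each elimination costs an additive number of vertices of the output.

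\item \textbf{Sketches for graph streams.} An algorithm that keeps $\operatorname{polylog}(n)$ bits about the edges of each vertex needs $\Omega(\log n/\log\log n)$ passes (Corollary~\ref{cor:sketch}). The $O(\log\log n)$-pass algorithm divides its space very unevenly among the vertices, and this turns out to be unavoidable.
\end{itemize}

\begin{figure}[t]
\centering
\begin{tabular}{|l|c|c|c|}\hline
\textbf{Model} & \textbf{Upper bound} & \textbf{Known lower bound} & \textbf{This paper}\\\hline\hline
Vertex stream & $1$ & $1$ & \\
Edge stream & $O(\log\log n)$ \cite{acgmw} & $\Omega(\log\log n)$ \cite{akns} & \\
Shared blackboard & $O\big(\frac{\log n}{\log\log n}\big)$ & $\Omega(\log\log n)$ \cite{akz} & $\Omega\big(\frac{\log n}{\log\log n}\big)$\\[2pt]\hline
\end{tabular}
\caption{Passes or rounds needed for a maximal independent set, with $\tilde O(n)$ space in the streaming models and $\operatorname{polylog}(n)$ bits per message on the blackboard.}\label{fig:results}
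\end{figure}

\subsection{Problem Definitions}

Graphs have vertex set $V=[n]$, and $n$ is assumed to exceed a sufficiently large absolute constant. We write $\log$ for the binary logarithm and $\ln$ for the natural one. In $G(n,p)$, every pair of vertices is an edge independently with probability $p$.

\begin{definition}[Approximate Maximality \cite{cdk}]
A set $I$ \emph{covers} its own vertices and their neighbors. An independent set is \emph{$\delta$-maximal} if it covers at least $\delta n$ vertices. The $1$-maximal independent sets are exactly the maximal ones.
\end{definition}

\begin{definition}[Blackboard Protocols]
A protocol with $r\ge1$ \emph{rounds} and \emph{bandwidth} $s\ge1$ has one player for each vertex, who knows the name of that vertex and the names of its neighbors. In round $t$, every player writes an $s$-bit message. The message may depend on the player's input and on the \emph{transcript} $\Pi_{t-1}$, which consists of all messages of rounds $1,\dots,t-1$. The output is a set of vertices determined by $\Pi_r$. A randomized protocol may also use public and private coins.
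\end{definition}

It is sometimes only required that each vertex learns whether it is in the output. One further round makes this information public, so our asymptotic bounds also hold under that convention.

\subsection{Prior Work}

\paragraph{Graph Streams.}
The quadratic bound for one pass over an edge stream was proved in~\cite{cdk} and independently by Assadi, Chen and Khanna~\cite{ack}. The $O(\log\log n)$-pass algorithm comes from Ahn et al.~\cite{acgmw}, and the matching lower bound from Assadi, Konrad, Naidu and Sundaresan~\cite{akns}.

\paragraph{Shared Blackboard.}
Lower bounds in this model must deal with the fact that every edge is known to two players. Their messages can cancel each other, which is how spanning forests are found in one round~\cite{agm}. Assadi, Kol and Oshman~\cite{ako} showed that finding a maximal independent set in one round requires bandwidth $n^{1/2-o(1)}$.

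The work closest to ours is by Assadi, Kol and Zhang~\cite{akz}. Their bound of $\Omega(n^{1/20^{r+1}})$ for $r$ rounds is, to our knowledge, the best previous one. It uses a recursive instance whose size grows polynomially with each round, and so it cannot go beyond $O(\log\log n)$ rounds. Any proof that goes further must use the limit on each individual message, since $O(\log\log n)$ rounds suffice if only the average message is short. The same number suffices in the congested clique with private messages~\cite{ggkmr}. Lower bounds based on locality~\cite{kmw,bbhors} do not apply here, as every message reaches every vertex.

\paragraph{Random Graphs.}
Feige et al.~\cite{fgnrt} bound the cliques that can be found in a random graph with few rounds of edge queries. Chen and Grossman~\cite{cg} prove broadcast lower bounds for planted clique in directed graphs, where players do not share edges. We borrow two general ideas. One is to cover independent sets by a few small ``containers'', which goes back to Kleitman and Winston~\cite{kw}. The other is to combine the solutions found on correlated inputs into a configuration that a random graph does not contain, as in Gamarnik and Sudan~\cite{gs}. Our proofs use no results from these papers.

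\section{Bounds for Maximal Independent Set}

\subsection{Upper Bound}

We begin with the protocol that the lower bound will match. It is the known degree reduction for random greedy~\cite{acgmw,ggkmr}, slowed down so that every message is short. We include the proof for completeness.

\begin{theorem}\label{thm:upper}
For $\log^3n\le s\le n$, there is a randomized protocol with bandwidth $s$ and $O(\log n/\log s)$ rounds that finds a maximal independent set of any graph with probability at least $1-1/n$.
\end{theorem}

\begin{proof}
Let $\kappa=\lfloor s/(20\log^2n)\rfloor\ge s^{1/4}$. We grow an independent set in $\lceil\log_\kappa n\rceil$ phases. Call a vertex \emph{live} if it is not yet covered. In phase $i$, the public coins sample each live vertex with probability $q_i=\min\{1,3\kappa^i\ln n/n\}$. Each sampled vertex writes down its sampled neighbors. Everyone then runs the greedy algorithm on the sample, in order of vertex names. In a second round, each vertex says whether it is still live. A phase with $q_i=1$, such as the last one, leaves no live vertex.

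We claim that after phase $i$, every live vertex $v$ has at most $n/\kappa^i$ live neighbors. Expose the coins in the greedy order. If a neighbor of $v$ is live at its turn and is sampled, then $v$ becomes covered. So the claim fails for $v$ only if the first $\lceil n/\kappa^i\rceil$ such coins all fail, which has probability at most $n^{-3}$.

Given the claim for phase $i-1$, a live vertex expects at most $3\kappa\ln n$ sampled neighbors in phase $i$. By a Chernoff bound it has at most $9\kappa\ln n$, except with probability $n^{-3}$. Their names fit in $s$ bits. A union bound over vertices and phases completes the proof.
\end{proof}

\subsection{Lower Bound for Exact and Approximate Maximality}

The lower bound rests on the following theorem, which we prove in Section~\ref{sec:random}.

\begin{theorem}\label{thm:random}
Consider a deterministic protocol with $r$ rounds and bandwidth $s$, and let $\lambda=rs+\lceil\ln n\rceil$. On $G\sim G(n,n^{-1/2})$, the probability that it outputs an independent set with more than $2000\,r\sqrt n\ln\lambda$ vertices is at most $1/n$.
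\end{theorem}

Small sets cannot cover a random graph, and this yields our main result. Exact maximality is the case $\gamma=0$, with $\ln(1/0)=\infty$.

\begin{theorem}\label{thm:main}
Let $0\le\gamma<1/16$. Suppose a randomized protocol with $r$ rounds and bandwidth $s$ outputs a $(1-\gamma)$-maximal independent set of $G\sim G(n,n^{-1/2})$ with probability greater than $2/n$. Then
\[
r\ \ge\ \frac{\min\{\ln(1/\gamma),\ \ln n\}}{16000\,\ln(s+\ln n)}.
\]
\end{theorem}

\begin{proof}
By averaging we may fix the coins. Let $p=n^{-1/2}$, $y=\frac14\min\{\ln(1/\gamma),\ln n\}$ and $\ell=\lfloor y\sqrt n\rfloor$.

For a fixed set of $\ell$ vertices, the number of uncovered vertices is binomial with mean $(n-\ell)(1-p)^\ell\ge ne^{-y}/2\ge n^{3/4}/2$. By a Chernoff bound, this number is at least $ne^{-y}/4>\gamma n$, except with probability $\exp(-n^{3/4}/16)$. There are at most $n^\ell\le\exp(\sqrt n\ln^2n)$ such sets. Hence, with probability at least $1-1/n$, every $(1-\gamma)$-maximal independent set has more than $y\sqrt n$ vertices.

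Together with Theorem~\ref{thm:random}, this gives $2000\,r\ln\lambda\ge y$. If $r\ge\ln n$ there is nothing to prove. Otherwise $\lambda\le(s+\ln n)^2$, and the bound follows.
\end{proof}

Call a multi-pass algorithm for edge streams \emph{vertex-based with sketch size $s$} if it works as follows. During a pass it keeps an $s$-bit sketch for each vertex. This sketch is computed from the edges at that vertex, the random coins, and all sketches from earlier passes. The output is computed from the sketches and the coins. Each pass is then one blackboard round, so we obtain:

\begin{corollary}\label{cor:sketch}
A vertex-based algorithm with sketch size $\operatorname{polylog}(n)$ needs $\Omega(\log n/\log\log n)$ passes to find a maximal independent set with constant probability. This holds even if the sketches are not linear and the stream has no deletions.
\end{corollary}

\section{Independent Sets in Random Graphs}\label{sec:random}

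We now prove Theorem~\ref{thm:random} by following the output $I$ backwards in time. After round $r$, the transcript determines $I$. We show that after round $t$, all but $O((r-t)k)$ vertices of $I$ already lie in two short \emph{lists}, where $k\approx(\ln\lambda)/p$. Each list comes from a small family that is determined by $\Pi_t$ and by edges not inside the list. At time $0$, such a list induces a random graph and has no independent set of size $k$. Hence $|I|=O(rk)$.

The step from $t$ to $t-1$ has three parts.
\begin{enumerate}
\item If a list contains a large independent set, then many pairs of that set are predictably non-edges. The bandwidth limit makes the graph of such pairs sparse. This lets a set of vertices $H$ compute small \emph{containers} for its part of $I$ from $\Pi_{t-1}$ and its own edges (Section~\ref{sec:containers}).
\item Cut the vertices into two sides. Given $\Pi_{t-1}$ and the edges across the cut, the two sides are independent. If the containers of both sides were unpredictable, resampling the sides would exhibit too many empty bipartite subgraphs across the cut. So at least one side has a list at time $t-1$ (Section~\ref{sec:lists}).
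\item Slide the cut along the vertex order. Where the predictable side changes, a predictable prefix and a predictable suffix contain all vertices but one (Section~\ref{sec:sweep}).
\end{enumerate}

\subsection{Parameters and Lists}

Fix the protocol, and let $p=n^{-1/2}$ and $G\sim G(n,p)$. The probability that $G$ has an independent set of size $\ell=\lceil3\sqrt n\ln n\rceil$ is at most $n^\ell e^{-p\ell(\ell-1)/2}\le1/n$. This proves the theorem when $\lambda>n^{1/100}$, so we assume $\ln n\le\lambda\le n^{1/100}$. Note that $r\le\lambda$, and that $\lambda$ is large because $n$ is. Set
\[
k=2\Big\lceil\frac{100\ln\lambda}{p}\Big\rceil,\qquad m=\frac{\lambda^3}{p},\qquad M=\frac{\lambda^{11}}{p},\qquad K=\lambda^5 .
\]
Then $200\ln\lambda\le pk\le201\ln\lambda$ and $k\ge\sqrt n\ge\lambda^{50}$.

For a pair of vertices $e$, let $x_e\in\{0,1\}$ indicate whether $e$ is an edge. For $H\subseteq V$, let $G[H]$ be the induced subgraph, and let $\partial H$ be the set of edges with exactly one endpoint in $H$. The \emph{exterior} of $H$ is the collection of all $x_e$ with $e\not\subseteq H$.

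An \emph{interval} is a set of consecutive vertices, possibly empty. The \emph{end segments} are the prefixes $A_j=\{1,\dots,j\}$ and the suffixes $B_j=V\setminus A_j$, for $0\le j\le n$.

\begin{definition}[Lists]
A \emph{list system} for time $t$ and end segment $A$ is a family $\cL_t(A)$ of subsets of $A$, called lists, that is a function of $(\Pi_t,\partial A)$. It must have at most $e^k$ lists, each with at most $M$ vertices.
\end{definition}

\subsection{From Lists to Containers}\label{sec:containers}

Order all pairs of vertices lexicographically. For $0\le t\le r$, an interval $H$ and a pair $e\subseteq H$, let
\[
p_e=\Pr\big[x_e=1\ \big|\ \Pi_t,\ \text{the exterior of }H,\ (x_f)_{f\subseteq H,\,f<e}\big].
\]
Let $F_t(H)$ be the graph on $H$ formed by the pairs with $p_e\le p/2$. Note that $F_0(H)$ is empty.

The next lemma is where we use that messages are simultaneous.

\begin{lemma}\label{lem:local}
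For $t\ge1$, the graph $F_t(H)$ is a function of $(\Pi_{t-1},\partial H,G[H])$.
\end{lemma}

\begin{proof}
Given $\Pi_t$ and the exterior of $H$, the law of $G[H]$ is the product measure conditioned on reproducing $\Pi_t$. Changing $G[H]$ does not change the input of any vertex outside $H$. So, by induction on the rounds, a graph on $H$ reproduces $\Pi_t$ exactly when, for all $i\le t$, every vertex of $H$ responds to $\Pi_{i-1}$ with its recorded round-$i$ message.

This condition is determined by $\Pi_{t-1}$, $\partial H$ and the round-$t$ messages of $H$. Those messages are in turn determined by $(\Pi_{t-1},\partial H,G[H])$. Thus this triple determines the conditional law. It also contains the values $x_f$ for $f\subseteq H$, and so it determines every $p_e$.
\end{proof}

The bandwidth limit makes $F_t(H)$ sparse on every subset.

\begin{lemma}\label{lem:sparse}
Fix $t$ and $H$. With probability at least $1-2n^{-6}$, every $U\subseteq H$ contains at most $168\lambda|U|/p$ pairs of $F_t(H)$.
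\end{lemma}

\begin{proof}
Fix a nonempty $U\subseteq H$. Let $N$ be the number of pairs of $F_t(H)$ inside $U$, and let $Z$ be the number of these pairs that are edges of $G$. We bound two exponential moments.

First, condition on $\Pi_t$ and the exterior of $H$, and reveal the pairs inside $H$ in order. Whether $e\in F_t(H)$ is known just before $x_e$ is revealed. If $e\in F_t(H)$, the conditional expectation of $(3/2)^{x_e}$ is $1+p_e/2\le e^{p/4}$. Therefore
\begin{equation}\label{eq:one}
\E\big[(3/2)^Ze^{-pN/4}\big]\le1 .
\end{equation}

Second, condition only on the exterior of $U$. This fixes the inputs of all vertices outside $U$, so $\Pi_t$ is determined by the messages of $U$ and has at most $2^{rs|U|}$ possible values. For each such value $\pi$, define $F^\pi$ like $F_t(H)$, but with $\pi$ substituted for the true transcript in the formula for $p_e$. If the resulting conditioning event has probability zero, leave $e$ out of $F^\pi$. Define $N^\pi$ and $Z^\pi$ accordingly.

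The variables $x_e$ with $e\subseteq U$ are still independent with mean $p$, and whether $e\in F^\pi$ depends only on the earlier ones. Since $\E[(2/3)^{x_e}]=1-p/3\le e^{-p/3}$, the conditional expectation of $(2/3)^{Z^\pi}e^{pN^\pi/3}$ is at most $1$. For the true transcript $\pi$ we have $(N^\pi,Z^\pi)=(N,Z)$. Summing over $\pi$ gives
\begin{equation}\label{eq:two}
\E\big[(2/3)^Ze^{pN/3}\big]\le2^{rs|U|}.
\end{equation}

The random variables in \eqref{eq:one} and \eqref{eq:two} have product $e^{pN/12}$. By Cauchy--Schwarz, $\E[e^{pN/24}]\le2^{rs|U|/2}$. Markov's inequality now gives
\[
\Pr\big[N>168\lambda|U|/p\big]\le e^{(rs-7\lambda)|U|}\le n^{-7|U|}.
\]
The sum of this bound over all nonempty $U$ is at most $2n^{-6}$.
\end{proof}

Orient $F_t(H)$ by repeatedly deleting a vertex of minimum degree, with ties broken by name, and directing its remaining pairs away from it. The \emph{star} of a vertex consists of the vertex and its out-neighbors. When the conclusion of Lemma~\ref{lem:sparse} holds, every star has at most $1+336\lambda/p$ vertices.

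\begin{definition}[Containers]
For $t\ge1$ and an interval $H$, the family $\cC_t(H)$ consists of all sets of size at most $m/2$ that are unions of at most $4\lambda$ stars of $F_t(H)$, including the empty set. For an end segment $A$, let
\[
\cD_t(A)=\{C\cup C' : C\in\cC_t(H),\ C'\in\cC_t(H')\text{ for some intervals }H,H'\subseteq A\}.
\]
\end{definition}

The family $\cD_t(A)$ has at most $(n+1)^{8\lambda+4}\le D:=\lfloor e^{\lambda^3}\rfloor$ members, each of size at most $m$. By Lemma~\ref{lem:local}, it is a function of $(\Pi_{t-1},\partial A,G[A])$.

\begin{lemma}\label{lem:contain}
Fix list systems $\cL_t(A)$ for all $0\le t\le r$ and all end segments $A$. With probability at least $1-n^{-3}$, the following holds for all $t$ and $A$, all intervals $H\subseteq A$, all $L\in\cL_t(A)$ and all independent sets $J\subseteq L\cap H$.
\begin{enumerate}
\item[(a)] If $t=0$, then $|J|<k$.
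\item[(b)] If $t\ge1$, then $|J\setminus C|<k$ for some $C\in\cC_t(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t$, $A$ and $H$, and condition on $\Pi_t$ and the exterior of $H$. Since $H\subseteq A$, this fixes $\partial A$ and hence $\cL_t(A)$.

Call a $k$-set $T\subseteq H$ \emph{lucky} if it is independent and at least half of its pairs lie outside $F_t(H)$. Reveal the pairs inside $H$ in order. For $e\notin F_t(H)$, the factor $(1-x_e)e^{p/2}$ has conditional expectation at most $1$. So the product of these factors, over the pairs of a fixed $T$ that lie outside $F_t(H)$, has expectation at most $1$. Consequently
\[
\Pr[T\text{ is lucky}]\le\exp\Big(-\frac p4\binom k2\Big)\le\lambda^{-24k}.
\]
At most $e^k(eM/k)^k\le e^k\lambda^{11k}$ sets of size $k$ lie inside a list. The probability that one of them is lucky is therefore at most $e^{-k}$.

Now take a union bound over all $t$, $A$ and $H$. With probability at least $1-n^{-3}$, no list contains a lucky set, and the conclusion of Lemma~\ref{lem:sparse} holds for all $t$ and $H$. Assume this. Part (a) follows because $F_0(H)$ is empty.

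For part (b), let $J'\subseteq J$ have at least $k$ vertices. None of its $k$-subsets is lucky, so by averaging, at least half of the pairs of $J'$ lie in $F_t(H)$. Some vertex of $J'$ thus has at least $(|J'|-1)/4$ out-neighbors in $J'$, and its star contains at least a quarter of $J'$. Starting from $J$, remove such stars until fewer than $k$ vertices remain. This takes at most $4\lambda$ stars, because $(3/4)^{4\lambda}n<1$. Their union has size at most $4\lambda(1+336\lambda/p)\le m/2$, so it belongs to $\cC_t(H)$.
\end{proof}

\subsection{From Containers to Earlier Lists}\label{sec:lists}

The members of $\cD_t(A)$ can be computed from $\Pi_{t-1}$, but they are not lists, because they also depend on $G[A]$. We split each of them into a part that lies in a list and a remainder that hardly recurs when $G[A]$ is resampled.

Once $(\Pi_{t-1},\partial A)$ is fixed, we write $\cD(\alpha)$ for the value of $\cD_t(A)$ when $G[A]=\alpha$. A \emph{copy} of $G[A]$ is a sample from its conditional law given $(\Pi_{t-1},\partial A)$.

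\begin{lemma}\label{lem:split}
Let $1\le t\le r$ and let $A$ be an end segment. There is a list system $\cL_{t-1}(A)$ with the following property. For each value of $(\Pi_{t-1},\partial A)$, one can assign a list $Q(P)\in\cL_{t-1}(A)$ to every $P\subseteq A$ with $|P|\le m$, so that independent copies $\alpha,\alpha'$ of $G[A]$ satisfy
\[
\Pr\Big[\exists P\in\cD(\alpha),\ \tilde P\in\cD(\alpha'):\ \big|\tilde P\cap(P\setminus Q(P))\big|>\frac k{2K}\Big]\le e^{-\lambda^{14}}.
\]
\end{lemma}

\begin{proof}
Fix $(\Pi_{t-1},\partial A)$. Draw independent copies $\alpha,\alpha_1,\dots,\alpha_W$, where $W=\lceil e^{2\lambda^{14}}\rceil$. For each $P$, define sets $Q_i(P)$ starting from $Q_0(P)=\emptyset$. If some $\tilde P\in\cD(\alpha_i)$ contains more than $k/(2K)$ vertices of $P\setminus Q_{i-1}(P)$, take the first such $\tilde P$, set $Q_i(P)=Q_{i-1}(P)\cup\tilde P$, and say that $P$ is \emph{hit} at step $i$. Otherwise set $Q_i(P)=Q_{i-1}(P)$.

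Each $P$ is hit at most $2Km/k\le\lambda^8$ times. Hence
\[
\sum_{i=1}^W\Pr\big[\text{some }P\in\cD(\alpha)\text{ is hit at step }i\big]\le D\lambda^8 .
\]
So there are a step $i$ and values of $\alpha_1,\dots,\alpha_{i-1}$ for which this probability, now over $\alpha$ and $\alpha_i$ only, is at most $D\lambda^8/W\le e^{-\lambda^{14}}$. Fix these choices and put $Q(P)=Q_{i-1}(P)$. This gives the stated inequality.

Let $\cL_{t-1}(A)$ consist of all unions of at most $\lambda^8$ members of $\cD(\alpha_1)\cup\dots\cup\cD(\alpha_{i-1})$, including the empty union. It contains every $Q(P)$. Its members have size at most $\lambda^8m=M$, and their number is at most $(WD+1)^{\lambda^8}\le e^{3\lambda^{22}}\le e^k$. All choices depend only on $(\Pi_{t-1},\partial A)$, so this is a list system.
\end{proof}

We next show that the remainders on the two sides of a cut cannot both hold a large part of one independent set. The reason is a property of the random graph alone.

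\begin{definition}[Holes and Grids]
An \emph{$h$-hole} between disjoint sets $R$ and $R'$ is a pair of $h$-sets $S\subseteq R$, $S'\subseteq R'$ with no edge between $S$ and $S'$. A \emph{grid} consists of pairwise disjoint sets $R_1,\dots,R_K,R'_1,\dots,R'_K$, each of size at most $m$, with a $(k/2)$-hole between $R_a$ and $R'_b$ for all $a,b\in[K]$.
\end{definition}

\begin{lemma}\label{lem:grid}
The probability that $G$ contains a grid is at most $e^{-k}$.
\end{lemma}

\begin{proof}
Fix the $2K$ sets. A $(k/2)$-hole between $R_a$ and $R'_b$ exists with probability at most
\[
(2em/k)^ke^{-pk^2/4}\le\lambda^{3k}\lambda^{-50k}\le e^{-k}.
\]
These $K^2$ events involve disjoint sets of pairs, so they are independent. The number of ways to choose the sets is at most $(n+1)^{2Km}\le e^{4K\lambda^4/p}\le e^{K^2k/2}$. A union bound gives probability at most $e^{-K^2k/2}\le e^{-k}$.
\end{proof}

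\begin{lemma}\label{lem:cut}
With probability at least $1-n^{-2}$, the following holds for all $1\le t\le r$ and $0\le j\le n$. Let $Q$ and $Q'$ be the assignments of Lemma~\ref{lem:split} for $(t,A_j)$ and $(t,B_j)$. Then for all $P\in\cD_t(A_j)$ and $P'\in\cD_t(B_j)$, there is no $k$-hole between $P\setminus Q(P)$ and $P'\setminus Q'(P')$.
\end{lemma}

\begin{proof}
Fix $t$ and $j$, and write $A=A_j$ and $B=B_j$. Condition on $\Pi_{t-1}$ and on the cut edges $X=\partial A=\partial B$. Holes between subsets of $A$ and subsets of $B$ depend only on $X$. Assume that $X$ has no grid with all $R_a\subseteq A$ and all $R'_b\subseteq B$. We show that the conditional probability of failure is then at most $n^{-4}$. Lemma~\ref{lem:grid} and a union bound over $t$ and $j$ give the result.

Given $X$, the inputs of the vertices in $A$ depend only on $G[A]$, and the inputs of the vertices in $B$ depend only on $G[B]$. A transcript occurs exactly when every vertex responds to each of its prefixes with the recorded message. This is the intersection of an event about $G[A]$ and an event about $G[B]$. So $\alpha=G[A]$ and $\beta=G[B]$ remain independent under our conditioning.

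Suppose that the failure probability exceeds $n^{-4}$. For each value of $\alpha$, number the members of $\cD_t(A)$ from $1$ to $D$, with repetitions if needed, and do the same for $\beta$ and $\cD_t(B)$. Some pair of numbers witnesses the failure with probability
\[
\varepsilon\ge n^{-4}/D^2\ge e^{-3\lambda^3}.
\]
Let $P(\alpha)$ and $P'(\beta)$ be the sets with these two numbers. Let $\phi(\alpha,\beta)\in\{0,1\}$ indicate a $k$-hole between $P(\alpha)\setminus Q(P(\alpha))$ and $P'(\beta)\setminus Q'(P'(\beta))$, so that $\E\phi=\varepsilon$.

Take independent copies $\alpha_1,\dots,\alpha_K$ and $\beta_1,\dots,\beta_K$. Two applications of Jensen's inequality, as in the K\H{o}v\'ari--S\'os--Tur\'an argument, give
\[
\E\prod_{a,b}\phi(\alpha_a,\beta_b)
=\E_{\alpha_1,\dots,\alpha_K}\Big[\Big(\E_\beta\prod_a\phi(\alpha_a,\beta)\Big)^{K}\Big]
\ge\Big(\E_\beta\big[(\E_\alpha\phi(\alpha,\beta))^K\big]\Big)^{K}
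\ge\varepsilon^{K^2}\ge e^{-3\lambda^{13}}.
\]
On the other hand, the event in Lemma~\ref{lem:split} occurs for some ordered pair of distinct copies on the same side with probability at most $2K^2e^{-\lambda^{14}}<e^{-3\lambda^{13}}$. So there is an outcome in which $\phi(\alpha_a,\beta_b)=1$ for all $a,b$ and none of these events occurs. In that outcome, let
\[
R_a=\big(P(\alpha_a)\setminus Q(P(\alpha_a))\big)\setminus\bigcup_{a'\ne a}P(\alpha_{a'}),
\]
and define $R'_b$ likewise. These sets are pairwise disjoint and have size at most $m$. Each was obtained from its remainder by deleting at most $K\cdot k/(2K)=k/2$ vertices. Thus every one of the $K^2$ holes leaves a $(k/2)$-hole between $R_a$ and $R'_b$. This is a grid in $X$, a contradiction.
\end{proof}

\subsection{Eliminating the Rounds}\label{sec:sweep}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $I$ be the output of the protocol, truncated to its first $\lfloor M\rfloor$ vertices if it is larger. Since $I$ is a function of $\Pi_r$, we may set $\cL_r(V)=\{I\}$, and $\cL_r(A)=\{\emptyset\}$ for all other end segments. For earlier times we use the list systems of Lemma~\ref{lem:split}.

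With probability at least $1-1/n$, the conclusions of Lemmas~\ref{lem:contain} and~\ref{lem:cut} both hold. Fix such a graph, and suppose that the output is independent. We prove the following claim by downward induction on $t$.

\medskip\noindent\emph{Claim. For each $0\le t\le r$ there are end segments $H_1,H_2$ and lists $L_1\in\cL_t(H_1)$, $L_2\in\cL_t(H_2)$ such that $|I\setminus(L_1\cup L_2)|\le(r-t)(6k+1)$.}
\medskip

For $t=r$, take $H_1=V$ and $H_2=\emptyset$. Now suppose the claim holds for some $t\ge1$, and let $J=I\cap(L_1\cup L_2)$. Call an end segment $A$ \emph{good} if some list in $\cL_{t-1}(A)$ contains all but at most $3k$ vertices of $J\cap A$.

\paragraph{Every cut has a good side.}
Fix $j$. For $i=1,2$, apply Lemma~\ref{lem:contain}(b) to the list $L_i$, the interval $H_i\cap A_j$ and the independent set $I\cap L_i\cap A_j$. The union of the two containers is a set $P\in\cD_t(A_j)$ that misses at most $2k$ vertices of $J\cap A_j$. In the same way, some $P'\in\cD_t(B_j)$ misses at most $2k$ vertices of $J\cap B_j$.

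By Lemma~\ref{lem:cut}, there is no $k$-hole between $P\setminus Q(P)$ and $P'\setminus Q'(P')$. Since $J$ is independent, one of these two sets contains fewer than $k$ vertices of $J$. If it is the first, the list $Q(P)$ shows that $A_j$ is good. If it is the second, the list $Q'(P')$ shows that $B_j$ is good.

\paragraph{Sliding the cut.}
The empty prefix $A_0$ is good. Let $j$ be the largest index for which $A_j$ is good. If $j=n$, take the good segments $V$ and $\emptyset$. Otherwise $A_{j+1}$ is not good, so $B_{j+1}$ is good, and we take $A_j$ and $B_{j+1}$. In both cases we have two good end segments that together omit at most one vertex. Their lists contain all but at most $6k+1$ vertices of $J$. This proves the claim for $t-1$.

\medskip
At $t=0$, Lemma~\ref{lem:contain}(a) shows that each of the two lists contains fewer than $k$ vertices of $I$. Therefore
\[
|I|\le r(6k+1)+2k\le9rk\le2000\,r\sqrt n\ln\lambda .
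\]
Since $r\le\lambda$, this is less than $\lfloor M\rfloor$. So no truncation took place, and $I$ is the whole output.
\end{proof}

\section{Conclusion}

Grouping the edges by vertex does not by itself make maximal independent sets easy to find. If every vertex is limited to polylogarithmically many bits, the vertices must still act in $\Theta(\log n/\log\log n)$ successive rounds, and this is already so on a random graph. More generally, the round complexity is $\Theta(\log n/\log s)$ for every bandwidth $s$ between $\log^3n$ and $n$. We made no attempt to optimize the constants.

Several questions remain open:
\begin{itemize}
\item For bandwidth $O(\log n)$, a factor of $\log\log n$ separates our bound from Luby's algorithm. Which is correct?
\item Does maximal matching also need $\Omega(\log n/\log\log n)$ rounds with polylogarithmic bandwidth?
\item What is the exact exponent in the bandwidth $n^{\Theta(1/r)}$? In particular, does one round require $n^{1-o(1)}$ bits?
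\end{itemize}

\end{document}
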